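\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prob}{Problem}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{A sphere with no inscribed regular crosspolytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge 3$ we construct a hypersurface in $\mathbb R^d$, bi-Lipschitz homeomorphic to the sphere and smooth outside one point, that does not contain the vertices of any regular crosspolytope. Thus the analogue of Toeplitz's square peg conjecture fails in all dimensions above two. We also construct smooth examples diffeomorphic to $S^1\times S^{d-2}$, and smooth spheres of a fixed size in which only arbitrarily small regular crosspolytopes can be inscribed.
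\end{abstract}

\maketitle

\section{Introduction}

In 1911 Toeplitz~\cite{toe1911} asked whether every Jordan curve in the plane contains the four vertices of a square. The answer is positive for smooth curves by Schnirelmann's theorem~\cite{shn1944}. In~\cite{asike} the same was proved for all rectifiable curves, continuing the symplectic approach of~\cite{grlo2021}. The history of the question can be found in~\cite{kleewa1991,mat2014}.

In higher dimensions the part of the square is played by the crosspolytope.

\begin{defn}
A \emph{regular crosspolytope} in $\mathbb R^d$ is the convex hull of $2d$ points $o\pm e_1,\ldots,o\pm e_d$, where the vectors $e_j$ are pairwise orthogonal and have a common length $r>0$. We call $o$ its \emph{center} and $r$ its \emph{radius}. It is \emph{inscribed} in a set $H$ if all these $2d$ points belong to $H$.
\end{defn}

\begin{prob}[Toeplitz's problem for crosspolytopes]
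\label{toeplitz}
Let $H\subset\mathbb R^d$ be homeomorphic to $S^{d-1}$. Is there a regular crosspolytope inscribed in $H$?
\end{prob}

For smooth $H$ a positive answer was announced in~\cite{gug1965}, but the argument given there is incorrect, as explained in~\cite{kar2009}. The smooth case was settled by Makeev~\cite{mak2001,mak2003} for $d=3$, and by Karasev for odd prime powers $d$~\cite[Theorem~2]{kar2009} and for powers of two~\cite{kar2010}. Some non-smooth convex surfaces have also been treated, namely the boundaries of non-angular convex bodies in these dimensions~\cite{kar2009,kar2010} and of simple polytopes in $\mathbb R^3$~\cite{akkar2013}. These results are obtained by smooth approximation, and the difficulty, as in the plane, is that the inscribed crosspolytopes could shrink to a point in the limit.

On the negative side, it was shown in~\cite{mat2009} that a natural test map approach to octahedra on metric $2$-spheres fails. This does not produce a surface without an inscribed octahedron, and to our knowledge no counterexample to Problem~\ref{toeplitz} was known in any dimension. Here we answer it for all $d\ge 3$. Smooth always means $C^\infty$.

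\begin{thm}
\label{sphere}
For every $d\ge 3$ there exists a hypersurface $H\subset\mathbb R^d$, bi-Lipschitz homeomorphic to $S^{d-1}$ and smooth at all its points but one, in which no regular crosspolytope is inscribed.

Moreover, $H$ can be chosen so that each of its sections by a hyperplane $x_d=\mathrm{const}$ is empty, is a point, or bounds a smooth strictly convex body that differs from a ball by an arbitrarily small relative error.
\end{thm}

The theorem is sharp in two ways. By~\cite{asike} there is no such example for $d=2$, since a bi-Lipschitz image of a circle is rectifiable. If $d$ is a prime power, then by~\cite{kar2009,kar2010} the singular point cannot be avoided.

The same construction shows that the smooth theorems need an assumption on the topology of $H$, and that they have no quantitative version in terms of the inner and outer radii.

\begin{thm}
\label{torus}
For every $d\ge 3$ there exists a smooth closed hypersurface in $\mathbb R^d$, diffeomorphic to $S^1\times S^{d-2}$, in which no regular crosspolytope is inscribed.
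\end{thm}

\begin{thm}
\label{shrink}
For every $d\ge 3$ there exists $R$ with the following property. For any $a>0$ there is a smoothly embedded sphere $S^{d-1}$ in $\mathbb R^d$ that encloses the unit ball, lies in the concentric ball of radius $R$, and has no inscribed regular crosspolytope of radius greater than $a$.
\end{thm}

Let us describe the idea. A crosspolytope inscribed in a round cylinder has two opposite facets inscribed in two equal sections. If a round tube narrows slowly, then these sections become unequal and nothing can be inscribed. But a closed tube has a widest place, and there the crosspolytopes reappear. We construct a helical tube of constant size that behaves, with respect to all crosspolytopes at once, as if it were narrowing all the time. The effect persists when the tube actually widens very slowly. Hence the tube can grow out of a point and then close up without passing through a widest place in this sense.

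We use the splitting of the $2d$ equations into sums and differences from~\cite{kar2009}. Periodic objects were proposed as a model for the shrinking of inscribed squares by Tao~\cite{tao2017}. In the plane his periodic problem has a positive answer~\cite{hug2024}, in contrast with our tube. Lemma~\ref{mean} below is a relative of the area argument of Karasev and Tao, see~\cite{tao2017} and the account in~\cite{mat2009}. The proofs do not depend on any of the cited results.

\section{Reduction to a fact about tubes}
\label{reduction}

Fix $d\ge3$ and put $n=d-1$. We write the points of $\mathbb R^d$ as $(u,t)$ with $u\in\mathbb R^n$, and call $t$ the \emph{height}. Put $\zeta(u)=u_1+iu_2\in\mathbb C$. Let $Q_\theta$ be the rotation of $\mathbb R^n$ that multiplies $\zeta(u)$ by $e^{i\theta}$ and keeps the other coordinates.

In Section~\ref{section} we choose a smooth compactly supported function $g:\mathbb C\to\mathbb R$ with $g(0)=0$. Given $g$, put
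$$
f_\epsilon(u)=\frac{|u|^2-n}{2}+g(\epsilon\zeta(u)),\qquad L_\epsilon=\{u\in\mathbb R^n: f_\epsilon(u)\le 0\}.
$$
We have $g(\epsilon\zeta(u))=O(\epsilon|u|)$, and the Hessian of $f_\epsilon$ differs from the identity by $O(\epsilon^2)$. So for small $\epsilon\ge0$ the set $L_\epsilon$ is a smooth strictly convex body that lies between the balls of radii $\sqrt n\pm O(\epsilon)$ centered at the origin. In particular $|u|\le 2\sqrt d$ on $L_\epsilon$. Our helical tube is
$$
T_\epsilon=\{(u,t): f_\epsilon(Q_{-t}u)=0\}.
$$

Let $\Omega\subset\mathbb R^d$ be the closed ball of radius $6d$ centered at the origin, and denote
$$
s=\sin 1,\quad c=\cos 1,\quad s_2=\sin 2,\quad c_2=\cos 2,\quad K=s^2(1-sc)>0.
$$
All three theorems will be deduced from the following fact about $T_\epsilon$ and its perturbations.

\begin{lem}
\label{main}
For a suitable $g$ there is a constant $C=C(d)$ such that the following holds for all sufficiently small $\epsilon,\delta\ge0$. Let $P:\Omega\to\mathbb R$ be a $\delta$-Lipschitz function with $|P|\le\delta$. Suppose that the points $(x\pm z_j,\pm w_j)\in\Omega$, $j=1,\ldots,d$, are the vertices of a regular crosspolytope, labeled so that $w_j\ge0$, and that the function
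$$
f_\epsilon(Q_{-t}u)+P(u,t)
$$
vanishes at all of them. Then $|w_j-1|\le C(\epsilon+\delta)$ for all $j$, and
\begin{equation}
\label{ineq}
K\epsilon^4+\frac1{2d}\sum_{j=1}^d\bigl(P(x+z_j,w_j)-P(x-z_j,-w_j)\bigr)\le C(\epsilon^5+\epsilon\delta+\delta^2).
\end{equation}
\end{lem}

For $P=0$ and small $\epsilon>0$ the inequality~(\ref{ineq}) is impossible. A perturbation $P$ that increases with $t$ makes the tube narrower upwards, and it contributes to~(\ref{ineq}) with the same sign as the term $K\epsilon^4$. This is the exact sense in which $T_\epsilon$ behaves like a narrowing tube.

\section{Choosing the section of the tube}
\label{section}

Nothing in this section depends on $d$. We use two complex variables $Z=A+iB$ and $X=X_1+iX_2$, and the identities
\begin{equation}
\label{trig}
s_2=2sc,\qquad cs_2-sc_2=s,\qquad c_2-c^2=-s^2.
\end{equation}

Let $g$ be a smooth compactly supported function that near the origin equals
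$$
g(Z)=A+AB+g_3(Z)+g_4(Z),
$$
where $g_k$ is a real homogeneous polynomial of degree $k$ in $A,B$, to be specified below. Consider the half-sum and the half-difference
\begin{align*}
S(Z,X,w)&=\tfrac12\bigl(g(e^{-iw}(X+Z))+g(e^{iw}(X-Z))\bigr),\\
D(Z,X,w)&=\tfrac12\bigl(g(e^{-iw}(X+Z))-g(e^{iw}(X-Z))\bigr).
\end{align*}
For small $Z$ and $X$ we have
\begin{align}
\label{S}
S={}&B\sin w+X_1\cos w+(AB+X_1X_2)\cos 2w\\
\notag &-(X_1A-X_2B)\sin 2w+S_3+S_4,\\
\label{D}
D={}&A\cos w+X_2\sin w+(X_1B+X_2A)\cos 2w\\
\notag &-\tfrac12(A^2-B^2+X_1^2-X_2^2)\sin 2w+D_3+D_4,
\end{align}
where $S_k$ and $D_k$ come from $g_k$ and are homogeneous of degree $k$ in $(Z,X)$.

Let $\kappa$ be a real parameter. By the implicit function theorem, for small $(Z,X,\kappa)$ the equation
\begin{equation}
\label{implicit}
\frac{w^2-1}2=S(Z,X,w)-cX_1+\kappa
\end{equation}
has a unique solution $w=W(Z,X,\kappa)$ close to $1$, and this solution is smooth. Put
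$$
\Delta(Z,X,\kappa)=D(Z,X,W(Z,X,\kappa)).
$$

In Taylor expansions we give \emph{weight} $1$ to $A$ and $B$, weight $2$ to $X_1$ and $\kappa$, and weight $3$ to $X_2$. From~(\ref{S}) and~(\ref{implicit}) we find, up to terms of weight at least $3$,
\begin{equation}
\label{W}
W=1+sB+\kappa+v(Z),\quad\text{where}\quad v(Z)=\Bigl(cs-\frac{s^2}2\Bigr)B^2+c_2AB.
\end{equation}
The terms of weight $3$ in $W$ that contain $X$ come from $X_1(\cos w-c)$ and from $-X_1A\sin2w$. They are
\begin{equation}
\label{W3}
-X_1(s^2B+s_2A).
\end{equation}

Now write
$$
\Delta(Z,0,\kappa)=\sum_{k=1}^4\Delta_k(Z,\kappa)+O(|Z|^5),
$$
where $\Delta_k$ is a homogeneous polynomial of degree $k$ in $A,B$, with coefficients depending smoothly on $\kappa$. By~(\ref{D}), the form $\Delta_1(Z,\kappa)$ is a multiple of $A$ for every $\kappa$. The \emph{circular mean} of a function of $Z$ is its average over the rotations $Z\mapsto e^{i\theta}Z$.

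\begin{lem}
\label{mean}
For any $g_3,g_4$ and any small $\kappa$, each polynomial $\Delta_k(\cdot,\kappa)$ has zero circular mean.
\end{lem}

\begin{proof}
Fix a small $a>0$, and put $\gamma(\theta)=g(ae^{i\theta})$ and $w(\theta)=W(ae^{i\theta},0,\kappa)$. On this circle
$$
S+D=\gamma(\theta-w),\qquad S-D=\gamma(\theta+\pi+w).
$$
Since $w$ is periodic, the integrals of $\gamma(\theta-w)(1-w')$ and of $\gamma(\theta+\pi+w)(1+w')$ over a period both equal the integral of $\gamma$. Subtracting them and using~(\ref{implicit}), we obtain
$$
\int_0^{2\pi}D\,d\theta=\int_0^{2\pi}Sw'\,d\theta=\int_0^{2\pi}\Bigl(\frac{w^2-1}2-\kappa\Bigr)w'\,d\theta=0.
$$
It remains to expand the left hand side in powers of $a$.
\end{proof}

\begin{lem}
\label{normal}
The polynomials $g_3$ and $g_4$ can be chosen so that
\begin{equation}
\label{nf}
\Delta_3(Z,0)=0,\qquad \Delta_4(Z,0)+v(Z)\Delta_2(Z,0)=\frac K8|Z|^4.
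\end{equation}
For this choice, up to terms of weight at least $5$,
\begin{equation}
\label{Xterms}
\Delta(Z,X,\kappa)=\Delta(Z,0,\kappa)+X_2(s+c_2A+csB)+X_1\bigl(c_2B+p(Z)\bigr)-scX_1^2,
\end{equation}
where $p$ is a quadratic form with circular mean $-\dfrac{s^2}{2c}|Z|^2$.
\end{lem}

\begin{proof}
For a polynomial $h$ put $h^-(Z)=\frac12\bigl(h(e^{-i}Z)-h(-e^iZ)\bigr)$. This operation multiplies $Z^k\bar Z^l$ by $\cos(k-l)$ if $k+l$ is odd, and by $-i\sin(k-l)$ if $k+l$ is even. The numbers $\cos1,\cos3,\sin2,\sin4$ are nonzero. Hence every real cubic form, and every real quartic form with zero circular mean, equals $h^-$ for some real form $h$ of the same degree.

Substituting~(\ref{W}) into~(\ref{D}) with $X=0$ and $\kappa=0$, we get
\begin{align*}
\Delta_2(Z,0)&=-s^2AB-\tfrac12s_2(A^2-B^2),\\
\Delta_3(Z,0)&=-\bigl(sv+\tfrac12cs^2B^2\bigr)A-sc_2B(A^2-B^2)+g_3^-\\
&=\tfrac12s^2(s-3c)AB^2-sc_2(2A^2B-B^3)+g_3^-.
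\end{align*}
Choose $g_3$ so that $\Delta_3(Z,0)=0$, and write it as the sum of $(\alpha_1A+\alpha_2B)|Z|^2$ and a harmonic cubic. Since
$$
AB^2=\tfrac14A|Z|^2-\tfrac14\operatorname{Re}Z^3,\qquad 2A^2B-B^3=-\tfrac14B|Z|^2+\tfrac34\operatorname{Im}Z^3,
$$
we have
\begin{equation}
\label{alpha}
\alpha_2=-\frac{sc_2}{4c}.
\end{equation}

The circular means of $A^2B^2$ and $B^2(A^2-B^2)$ are $|Z|^4/8$ and $-|Z|^4/4$, and the polynomials odd in $A$ have zero circular mean. So by~(\ref{trig}) the circular mean of $v(Z)\Delta_2(Z,0)$ is
$$
\frac18\Bigl(s_2\Bigl(cs-\frac{s^2}2\Bigr)-s^2c_2\Bigr)|Z|^4=\frac{s^2-s^3c}8|Z|^4=\frac K8|Z|^4.
$$
By Lemma~\ref{mean} the form $\Delta_4(Z,0)+v(Z)\Delta_2(Z,0)-\frac K8|Z|^4$ has zero circular mean. The polynomial $g_4$ enters this form only through the summand $g_4^-$, and does not affect $\Delta_3$. Hence we can choose $g_4$ to satisfy~(\ref{nf}).

Now we collect the terms of weight at most $4$ in $\Delta$ that contain $X$. By~(\ref{W}) and~(\ref{W3}), the summands of~(\ref{D}) contribute as follows:
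$$
\begin{array}{ll}
A\cos w: & X_1(s^3AB+ss_2A^2),\\[2pt]
X_2\sin w: & X_2(s+csB),\\[2pt]
(X_1B+X_2A)\cos2w: & X_1(c_2B-2ss_2B^2)+c_2X_2A,\\[2pt]
-\frac12(A^2-B^2+X_1^2-X_2^2)\sin2w:\quad & -scX_1^2,\\[2pt]
D_3: & X_1q(Z),
\end{array}
$$
and $D_4$ contributes nothing. Here
$$
q(Z)=\tfrac12\bigl(\nabla g_3(e^{-i}Z)\cdot e^{-i}-\nabla g_3(-e^iZ)\cdot e^i\bigr),
$$
the dot being the scalar product in $\mathbb C=\mathbb R^2$. The circular mean of $\nabla g_3$ is $2|Z|^2(\alpha_1,\alpha_2)$, and $\frac12(e^{-i}-e^i)$ is the vector $(0,-s)$. So the circular mean of $q$ is $-2s\alpha_2|Z|^2$. This gives~(\ref{Xterms}) with
$$
p=ss_2(A^2-2B^2)+s^3AB+q.
$$
By~(\ref{alpha}) and~(\ref{trig}) the circular mean of $p$ is
$$
\Bigl(-\frac{ss_2}2+\frac{s^2c_2}{2c}\Bigr)|Z|^2=-\frac{s^2}{2c}|Z|^2. \qedhere
$$
\end{proof}

From now on $g$ is fixed as in Lemma~\ref{normal}.

\section{Calculating the obstruction}
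\label{obstruction}

In this section we prove Lemma~\ref{main}. The implied constants depend only on $d$. For a quantity $y_j$ depending on $j=1,\ldots,d$ we write $\av y=\frac1d\sum_jy_j$.

Let $r$ be the radius of the crosspolytope, and let $\lambda=r^2/d$. The matrix with rows $(z_j,w_j)$ is $r$ times an orthogonal matrix, so its columns are orthogonal as well. This means that
\begin{equation}
\label{columns}
\av{w^2}=\lambda,\qquad \av{wz}=0,\qquad \av{(y\cdot z)(y'\cdot z)}=\lambda\,y\cdot y'\quad\text{for all } y,y'\in\mathbb R^n.
\end{equation}
Put $Z_j=A_j+iB_j=\epsilon\zeta(z_j)$ and $X=X_1+iX_2=\epsilon\zeta(x)$. These numbers are $O(\epsilon)$, and~(\ref{columns}) gives
\begin{equation}
\label{moments}
\av{wA}=\av{wB}=\av{AB}=0,\qquad \av{A^2}=\av{B^2}=\lambda\epsilon^2.
\end{equation}
In particular, a quadratic form $h$ with circular mean $\beta|Z|^2$ has $\av{h(Z)}=2\beta\lambda\epsilon^2$, whatever the position of the crosspolytope.

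In this section a subscript $j$ on $S$ or $D$ denotes the value at $(Z_j,X,w_j)$, and
$$
P_j^\pm=\tfrac12\bigl(P(x+z_j,w_j)\pm P(x-z_j,-w_j)\bigr).
$$
Take the half-difference and the half-sum of the equations at two opposite vertices. Since $|z_j|^2=d\lambda-w_j^2$, we obtain
\begin{gather}
\label{odd}
x\cdot z_j+D_j+P_j^-=0,\\
\label{even}
\frac{w_j^2-1}2=S_j-cX_1+\kappa+P_j^+,\qquad\text{where}\quad\kappa=cX_1+\frac{|x|^2+d(\lambda-1)}2.
\end{gather}

\subsection*{Locating the crosspolytope}
The function $g(\epsilon e^{-it}\zeta(u))+P(u,t)$ is $O(\epsilon+\delta)$-Lipschitz on $\Omega$, so~(\ref{odd}) gives $x\cdot z_j=O((\epsilon+\delta)r)$. Since $\av{(x\cdot z)^2}=|x|^2r^2/d$, we get $x=O(\epsilon+\delta)$. Note that this does not require a lower bound on $r$. Averaging~(\ref{even}) we find
\begin{equation}
\label{lambda}
(d-1)(\lambda-1)=-|x|^2-2\av{S+P^+}.
\end{equation}
As $S_j=O(\epsilon)$, we have $\lambda=1+O(\epsilon+\delta)$. Then~(\ref{even}) gives $w_j=1+O(\epsilon+\delta)$, which is the first claim of the lemma.

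Now $X=O(\epsilon^2+\epsilon\delta)$, and~(\ref{S}) and~(\ref{D}) show that
$$
S_j=sB_j+O(\epsilon^2+\epsilon\delta),\qquad D_j=cA_j+O(\epsilon^2+\epsilon\delta).
$$
Besides, $\av B=\av{(1-w)B}=O(\epsilon^2+\epsilon\delta)$. So~(\ref{lambda}) improves to
\begin{equation}
\label{kappa}
\lambda=1+O(\epsilon^2+\delta),\qquad \kappa=O(\epsilon^2+\delta).
\end{equation}
By~(\ref{columns}) we have $\av{(x\cdot z)A}=\lambda X_1$ and $\av{(x\cdot z)B}=\lambda X_2$. Multiplying~(\ref{odd}) by $A_j$ or by $B_j$ and averaging, we obtain
\begin{equation}
\label{X}
X_1=-c\epsilon^2+O(\epsilon^3+\epsilon\delta),\qquad X_2=O(\epsilon^3+\epsilon\delta).
\end{equation}
Thus the weights of Section~\ref{section} agree with the actual sizes. A monomial in $A_j,B_j,X_1,X_2,\kappa$ of weight at least $3$ is $O(\epsilon^3+\delta)$, and a monomial of weight at least $5$ is $O(\epsilon^5+\epsilon\delta+\delta^2)$. Below the sign $\approx$ denotes equality up to $O(\epsilon^5+\epsilon\delta+\delta^2)$.

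Comparing~(\ref{even}) with~(\ref{implicit}) we see that
$$
w_j=W(Z_j,X,\kappa+P_j^+)=W(Z_j,X,\kappa)+O(\delta).
$$
Since $\partial D/\partial w=O(\epsilon)$, it follows that $D_j\approx\Delta(Z_j,X,\kappa)$.

\subsection*{Combining the equations}
We average the equations~(\ref{odd}) with the multipliers $\mu_j=w_j-sB_j$. By~(\ref{W}) and~(\ref{moments}) they satisfy
\begin{equation}
\label{mu}
\mu_j=1+\kappa+v(Z_j)+O(\epsilon^3+\delta),\qquad \av{\mu A}=0,\qquad \av{\mu B}=-s\lambda\epsilon^2.
\end{equation}
We have $\av{\mu\,(x\cdot z)}=-s\lambda X_2\approx-sX_2$ and $\av{\mu P^-}\approx\av{P^-}$. Hence
\begin{equation}
\label{sum}
-sX_2+\av{\mu\,\Delta(Z,X,\kappa)}+\av{P^-}\approx0.
\end{equation}
Let us evaluate the middle term by~(\ref{Xterms}).

Consider $\Delta(Z,0,\kappa)$ first. Its linear part is a multiple of $A$, so $\av{\mu\Delta_1(Z,\kappa)}=0$. By Lemma~\ref{mean} and~(\ref{moments}) we have $\av{\Delta_2(Z,\kappa)}=0$ exactly, so~(\ref{mu}) gives
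$$
\av{\mu\Delta_2(Z,\kappa)}\approx\av{v(Z)\Delta_2(Z,0)}.
$$
For $k=3,4$ we have $\mu_j\Delta_k(Z_j,\kappa)\approx\Delta_k(Z_j,0)$. Therefore, by~(\ref{nf}),
$$
\av{\mu\,\Delta(Z,0,\kappa)}\approx\frac K8\av{|Z|^4}.
$$

The other terms of~(\ref{Xterms}) are found from~(\ref{moments}), (\ref{kappa}), (\ref{X}) and~(\ref{mu}):
\begin{align*}
X_2\av{\mu(s+c_2A+csB)}&\approx sX_2,\\
c_2X_1\av{\mu B}&\approx scc_2\,\epsilon^4,\\
X_1\av{\mu\,p(Z)}&\approx(-c\epsilon^2)\Bigl(-\frac{s^2}c\,\epsilon^2\Bigr)=s^2\epsilon^4,\\
-scX_1^2\av\mu&\approx-sc^3\epsilon^4.
\end{align*}
The first of them cancels the first term of~(\ref{sum}). By~(\ref{trig}) the last three add up to
$$
\bigl(s^2+sc(c_2-c^2)\bigr)\epsilon^4=(s^2-s^3c)\epsilon^4=K\epsilon^4.
$$
So~(\ref{sum}) becomes
$$
K\epsilon^4+\frac K8\av{|Z|^4}+\av{P^-}\approx0.
$$
The second summand is nonnegative, and~(\ref{ineq}) follows. Lemma~\ref{main} is proved.

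\section{Closing the tube up to a sphere}
\label{closing}

Let us prove Theorem~\ref{sphere}. Fix a continuous function $\rho_1$ on $[0,6]$, smooth and positive on $(0,6)$, such that
$$
\rho_1(t)=t\quad\text{on }[0,1],\qquad \rho_1(t)=\sqrt{6-t}\quad\text{on }[2,6].
$$
Fix also a smooth function $\chi:[0,6]\to[0,1]$ that equals $1$ on $[0,3]$ and $0$ on $[4,6]$. For a small $\eta>0$ put
$$
\rho(t)=\eta^5\rho_1(t),\qquad \epsilon(t)=\eta\chi(t),\qquad \varphi(t)=\int_1^t\frac{dt'}{\rho(t')},
$$
and define
$$
H=\bigl\{(\rho(t)Q_{\varphi(t)}y,\,t):\ 0<t<6,\ y\in\partial L_{\epsilon(t)}\bigr\}\cup\{(0,0),(0,6)\}.
$$
The implied constants below do not depend on $\eta$.

\subsection*{The shape of the hypersurface}
The horizontal sections of $H$ are as required. Above the height $4$ the set $H$ coincides with the paraboloid
\begin{equation}
\label{parab}
|u|^2=n\eta^{10}(6-t),
\end{equation}
so $H$ is smooth everywhere except the origin. Let $\nu_t:S^{n-1}\to\partial L_{\epsilon(t)}$ be the radial projection. Parametrize $H$ by $(\theta,t)\mapsto(\rho(t)Q_{\varphi(t)}\nu_t(\theta),t)$, modifying $\varphi$ above the height $4$, where it does not affect $H$, to be constant near $t=6$. Treating $t$ near $0$ and $\sqrt{6-t}$ near $6$ as polar radii, we obtain a homeomorphism $S^{d-1}\to H$ that is a diffeomorphism outside one pole. Near this pole it is given by
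$$
\Psi(y)=\bigl(\eta^5|y|\,Q_{\eta^{-5}\log|y|}\,\nu_0(y/|y|),\ |y|\bigr),\qquad y\in\mathbb R^n,\quad 0<|y|\le1,\qquad\Psi(0)=0.
$$
A dilation of $y$ corresponds to a similarity of $\mathbb R^d$ with the same ratio. So it is enough to compare $|\Psi(y)-\Psi(y')|$ with $|y-y'|$ when $|y'|\le|y|=1$. For $|y'|\le1/2$ both distances lie between two positive constants (depending on $\eta$), and on the annulus $1/2\le|y'|\le1$ the map $\Psi$ is a smooth embedding. Thus the parametrization is locally bi-Lipschitz, and by compactness it is bi-Lipschitz.

\subsection*{The absence of crosspolytopes}
Assume that a regular crosspolytope of radius $r$ is inscribed in $H$, and let $t_0\in(0,6)$ be the height of its center. One of the vectors $e_j$ has its first coordinate at least $r/\sqrt d$ in absolute value, while $|u|\le2\sqrt d\,\rho(t)$ on $H$. Therefore
\begin{equation}
\label{size}
r\le2d\max\{\rho(t): t\in[0,6],\ |t-t_0|\le r\}.
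\end{equation}
In particular $r=O(\eta^5)$.

If $t_0\ge5$, then all the vertices lie on the paraboloid~(\ref{parab}). For a quadratic function $F$ we have $F(o+e_j)-F(o-e_j)=2\nabla F(o)\cdot e_j$, so the center $o$ is a critical point of $|u|^2+n\eta^{10}t$. This function has no critical points, a contradiction.

Now let $t_0\le5$ and $\rho_0=\rho(t_0)$. On $[0,11/2]$ we have $\rho'=O(\eta^5)$. So $\rho_0=O(\eta^5t_0)$, and~(\ref{size}) gives $r\le3d\rho_0$ for small $\eta$. Introduce new coordinates $(u,\tau)$ by the similarity
$$
(u,\tau)\mapsto(\rho_0Q_{\varphi(t_0)}u,\ t_0+\rho_0\tau).
$$
For $|\tau|\le6d$ the height $t=t_0+\rho_0\tau$ stays in $(0,11/2)$. Put
$$
k(\tau)=\rho(t)/\rho_0,\qquad \psi(\tau)=\varphi(t)-\varphi(t_0),\qquad \epsilon_0=\epsilon(t_0).
$$
Then $k'=\rho'(t)$ and $\psi'=1/k$. Hence, as functions of $\tau\in[-6d,6d]$ and in the $C^1$ norm,
$$
k-1=O(\eta^5),\qquad \psi-\tau=O(\eta^5),\qquad \epsilon(t)-\epsilon_0=O(\eta^6).
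$$
In the new coordinates the center has height $0$. The vertices satisfy $|\tau|\le3d$ and $|u|\le2\sqrt d\,k\le3d$, so they lie in $\Omega$. The equation of $H$ is $k^2f_{\epsilon(t)}(Q_{-\psi}u/k)=0$, which can be written as $f_{\epsilon_0}(Q_{-\tau}u)+P=0$ with
$$
P=-\frac n2(k^2-1)+P_1,\qquad P_1=k^2g\bigl(\epsilon(t)k^{-1}e^{-i\psi}\zeta(u)\bigr)-g\bigl(\epsilon_0e^{-i\tau}\zeta(u)\bigr).
$$
In $C^1(\Omega)$ the two arguments of $g$ are $O(\eta)$ and differ by $O(\eta^6)$. Since $g(0)=0$, it follows that $P_1=O(\eta^6)$ in $C^1(\Omega)$.

So Lemma~\ref{main} applies with $\epsilon=\epsilon_0\le\eta$ and $\delta=O(\eta^5)$. For small $\eta$ we have $C\epsilon_0\le K/2$, and the lemma gives $w_j\ge1/2$ and
\begin{equation}
\label{final}
\frac K2\epsilon_0^4+\frac n{4d}\sum_{j=1}^d\bigl(k(-w_j)^2-k(w_j)^2\bigr)\le O(\eta^6).
\end{equation}

If $t_0\le3$, then $\epsilon_0=\eta$ and the sum in~(\ref{final}) is $O(\eta^5)$, which is impossible for small $\eta$. If $3\le t_0\le5$, then
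$$
k(\tau)^2=1-\frac{\eta^5\tau}{\sqrt{6-t_0}},
$$
so every term of the sum is at least $\eta^5/2$. Again~(\ref{final}) is impossible for small $\eta$. Theorem~\ref{sphere} is proved.

\section{The case of smooth hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{torus}]
We bend the tube $T_\epsilon$ along a large circle. Take a small $\epsilon>0$ and an integer $N\ge\epsilon^{-5}$, and put
$$
\Phi(u,t)=\Bigl((N+u_1)\cos\frac tN-N,\ u_2,\ldots,u_n,\ (N+u_1)\sin\frac tN\Bigr).
$$
The tube is $2\pi$-periodic in $t$ and the map $\Phi$ is $2\pi N$-periodic. So $\Phi(T_\epsilon)$ is a smooth closed hypersurface, diffeomorphic to $S^1\times S^{d-2}$. It lies within the distance $2\sqrt d$ of the circle $\Phi(0,\mathbb R)$.

Assume that a regular crosspolytope of radius $r$ is inscribed in it. Its vertices satisfy $|u_2|\le2\sqrt d$, hence $r\le2d$, as in~(\ref{size}). Rotate $\mathbb R^d$ along the circle so that the point of the circle nearest to the center of the crosspolytope becomes the origin. Then the center has height $0$ and norm at most $r+2\sqrt d\le4d$, so the vertices lie in $\Omega$. The hypersurface becomes the image under $\Phi$ of a vertical translate of $T_\epsilon$, that is, of the tube $T_\epsilon$ rotated by some $Q_\theta$.

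On $\Omega$ a local inverse of $\Phi$ differs from the identity by $O(1/N)$ in the $C^1$ norm. Therefore, after applying $Q_{-\theta}$, the hypersurface is given in $\Omega$ by $f_\epsilon(Q_{-t}u)+P=0$, where $P=O(\epsilon^5)$ in $C^1(\Omega)$. Lemma~\ref{main} yields $K\epsilon^4\le O(\epsilon^5)$, which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shrink}]
Take $H$ from Section~\ref{closing}. For an integer $m\ge2$ change the functions $\rho$ and $\epsilon$ smoothly on $(0,1/m)$, keeping $0<\rho\le1/m$ and $0\le\epsilon\le\eta$ there, so that $\rho(t)=\sqrt t$ and $\epsilon(t)=0$ near $t=0$. With the same $\varphi$, this gives a smoothly embedded sphere $H_m$ that coincides with $H$ above the height $1/m$. All the spheres $H_m$ enclose one fixed ball and lie in another fixed ball.

Every limit point of a sequence of points of $H_m$, as $m\to\infty$, belongs to $H$. If for infinitely many $m$ there were regular crosspolytopes inscribed in $H_m$ with radii bounded away from zero, then a subsequence of them would converge to a regular crosspolytope inscribed in $H$. This contradicts Theorem~\ref{sphere}. So for large $m$ all the inscribed crosspolytopes of $H_m$ are as small as we wish, and it remains to apply a similarity not depending on $m$.
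\end{proof}

\section{Conclusion}

When $d$ is a prime power, every sphere $H_m$ from the last proof does have inscribed regular crosspolytopes, by~\cite{kar2009,kar2010}. Each of them has a vertex below the height $1/m$, so they all collapse to the singular point of $H$. The degeneration that obstructs the passage from smooth to continuous spheres therefore really occurs in all these dimensions $d\ge3$.

The construction needs a plane of rotation orthogonal to the axis of the tube, so it says nothing about the original conjecture of Toeplitz. Our hypersurfaces are not convex. We also leave undecided the case of smooth spheres when $d$ is not a prime power, and the question whether a polyhedral sphere with finitely many faces can be a counterexample.

\end{document}
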